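\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\e}{\varepsilon}
\newcommand{\tG}{\widetilde G}
\newcommand{\tg}{\widetilde g}
\newcommand{\sk}{\mathsf k}
\newcommand{\sfc}{\mathsf c}
\newcommand{\rd}{\mathrm d}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\av}{av}

\title{Extended states for a random Schr\"odinger operator\\ on $\R^3$ at fixed coupling}
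\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the operator $-\Delta+\lambda V$ on $\R^3$, where $V$ is a stationary Gaussian potential of finite range, generated by obstacles with a continuous distribution of sizes. We prove that for every sufficiently small fixed $\lambda>0$ it almost surely has absolutely continuous spectrum, and that the time averaged mean square displacement grows at least linearly as time tends to infinity. No scaling limit is taken. The proof replaces the potential by an absorbing self-energy and exchanges it back in small steps. The rare regions where a step fails are repaired on a later scale.
\end{abstract}

\noindent{\bf AMS 2020 Subject Classification:} 82B44, 81Q10, 60H25

\section{Introduction}

A quantum particle in a weak random potential in three dimensions is expected to escape to infinity diffusively. Erd\H os, Salmhofer and Yau \cite{ESY1,ESY2} derived the heat equation for such a particle in $\R^d$, $d\ge3$, in a limit where the coupling $\lambda$ tends to zero and the time is of order $\lambda^{-2-\kappa}$. Such a result leaves open whether the particle is trapped at a later time, and so it does not determine the spectral type. The extended states conjecture asserts that for small fixed $\lambda$ it is not trapped. We prove this for a class of potentials in the continuum.

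The Hamiltonian is $H=-\Delta+\lambda V$ on $L^2(\R^3)$, with
\begin{equation}\label{V}
V(x)=\int_{\R^3\times(0,1]}B_\sigma(x-y)\,W(\rd y\,\rd\sigma),\qquad
B_\sigma(x)=r(\sigma)^{-3}B\big(x/r(\sigma)\big).
\end{equation}
Here $W$ is a real white noise. The profile $B\ge0$ is smooth, is supported in the unit ball and has integral one. We assume that $\log r$ is a Lipschitz function of $\log\sigma$ and that, for some $\beta>0$,
\begin{equation}\label{r}
c\,\sigma^{1/100}\le r(\sigma)\le C\sigma^{\beta}.
\end{equation}
The field $V$ is stationary and Gaussian, has finite range, and is many times differentiable. One may take $r(\sigma)=\min(1,(\sigma/\sigma_1)^{1/100})$ with any $\sigma_1>0$. Then $V$ is the Gaussian counterpart of the potential in \cite{ESY2}, plus an arbitrarily weak admixture of smaller obstacles. Since $V$ grows at most like $\sqrt{\log|x|}$, the operator $H$ is essentially self-adjoint.

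For $f\in C_c^\infty(\R)$ define the mean square displacement of a particle started in the unit cube $\Lambda$ by
\[
M_f(T)=\frac2T\int_0^\infty e^{-2t/T}\,\bE\,\big\||x|\,e^{-itH}f(H)1_\Lambda\big\|_{HS}^2\,\rd t .
\]

\begin{theorem}\label{main}
Let $0<\delta<1/26$. There is $\lambda_0>0$ such that the following holds for every $0<\lambda<\lambda_0$, with $I=[\lambda^{1/26},\lambda^\delta]$.

(i) Almost surely $I\subset\sigma_{ac}(H)$. Moreover, for almost every $E\in I$, the boundary value $\im(H-E-i0)^{-1}(0,0)$ is positive with positive probability.

(ii) If $f$ does not vanish identically on $I$, then $\liminf_{T\to\infty}M_f(T)/T>0$.
\end{theorem}

The theorem is restricted to Gaussian fields that contain arbitrarily small obstacles, and to an energy window that depends on $\lambda$. We do not treat the Poisson potential of \cite{ESY2}. We also prove neither purity of the absolutely continuous spectrum nor the heat equation at fixed $\lambda$.

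In the continuum, the Boltzmann limit was established by Spohn \cite{Sp} and by Erd\H os and Yau \cite{EY}. The first diffusive scales were reached in \cite{ESY1,ESY2} and, by another method, in \cite{He}. All these results require $\lambda\to0$. At fixed coupling, extended states have long been known on trees \cite{Kl} and for decaying potentials \cite{RS,Bo}.

On $\mathbb Z^d$ there has been recent progress. Black, Drogin and Hern\'andez \cite{BDH} reached longer diffusive scales by resolvent methods. A preprint of OpenAI \cite{OA} establishes absolutely continuous spectrum for weak uniform disorder in $d\ge3$. Following it, Yang and Yin \cite{YY} proved delocalization and universality in finite volume, and Gao \cite{Ga} proposed a proof of diffusion at fixed disorder. On the lattice each random variable is a rank one perturbation, while in the continuum it has infinite rank. We know of no earlier proof of absolutely continuous spectrum for a Schr\"odinger operator on $\R^d$ with a stationary random potential of finite range. We use no result of \cite{OA,YY,Ga}.

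Several ideas in the proof come from other work.
\begin{itemize}
\item Exchanging absorption for Gaussian noise is the flow method of random matrix theory \cite{SW,YaYi}. It was applied to the Anderson model in \cite{YY}.
\item The use of the $L^4$ norm of the resolvent to control recollisions is from \cite{BDH}.
\item The network with conductances $|G(x,y)|^2$, and a lattice version of the drift formula \eqref{drift}, appear in \cite{Ga}. We control its fluctuations by a matrix martingale, as Kyng and Sachdeva \cite{KS} do for randomized Schur complements.
\item The treatment of rare regions borrows from multiscale analysis \cite{FS}, from the free sites of \cite{BK} and from the resampling of \cite{MT}.
\end{itemize}
We know \cite{OA} only from its abstract and from the accounts in \cite{YY,Ga}, and our overall plan may well overlap with it.

\section{Reference operators}

\subsection{Notations}

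Fix $E\in I$ and put $k=\sqrt E$. After replacing $x$ by $x/k$ and dividing by $E$, the energy equals $1$ and the potential has the law of
\begin{equation}\label{V2}
V(x)=\int_{\R^3\times(0,\nu_0]\times[0,1]}B_\sigma(x-y)\,W(\rd y\,\rd\sigma\,\rd\upsilon),\qquad\nu_0=\lambda^2/k .
\end{equation}
The coordinate $\upsilon$ only serves to split the noise into independent fractions. The new radius is $k\,r(\sigma/\nu_0)$, and we call it $r(\sigma)$ again. Since $\nu_0^{1/100}\le k\le\nu_0^{\delta/4}$, it satisfies \eqref{r} with the same constants and with $\min(\beta,\delta/4)$ in place of $\beta$. We keep the letter $\beta$ for this number. The small parameter is $\nu_0$.

Let $\eta\le\nu_0^{20}$. Until Section \ref{sec:end} we work on the torus $\T$ of side $N=\lceil\eta^{-3}\rceil$. Put
\[
b=\beta/100,\qquad K=\lceil10^{10}b^{-2}\beta^{-1}\rceil,\qquad p=3K .
\]
To a \emph{level} $s$ we attach the parameters
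\[
\e=s^b,\qquad\zeta=s^{b/1000},\qquad\ell=s^{-2},\qquad\tau\in[\e^{1/4}/2,\e^{1/4}].
\]
The first level is $s_0=\nu_0+\eta-\eta^3$, and the level after $s$ is $e^{-\tau}s$. We choose the numbers $\tau$ so that the last level is $\eta$. The passage from one level to the next is a \emph{sweep}. Let $s_k$ be the first level below $s_{k-1}^K$, and put $L_k=s_k^{-3}$. The passage from $s_{k-1}$ to $s_k$ is \emph{stage} $k$.

Constants depend only on $B$, $r$ and $\delta$, and $\nu_0$ is taken small after all of them are fixed. A quantity is \emph{negligible} if it is $O(s^n)$ for every $n$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

\subsection{The propagator}

At the end of each stage some regions, the \emph{holes}, are given up. The holes of stage $k$ come in groups. A group consists of at most $p$ balls of radius at most $2s_k^{-1/100}$, and different groups are at distance at least $L_k$. Let $\mathcal Z$ be the union of the holes made so far. It fills less than $1/1000$ of $\T$. Put
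\[
X=\T\setminus\mathcal Z,\quad X_j=\{\dist(\cdot,\mathcal Z)\ge j\},\quad
\varrho=\min(1,\dist(\cdot,\mathcal Z)),\quad\omega=\varrho^{4/\beta}.
\]
Let $X^+$ be a closed neighbourhood of $X$. Its radius is initially $3$ and is reduced by $s^2$ in every descent step (Section \ref{sec:ops}), so it stays above $2$. This leaves room for interior elliptic estimates.

Let $\Gamma(x)$ be $1/(4\pi|x|)$ times a smooth radial cutoff, equal to one for $|x|\le1/4$ and to zero for $|x|\ge1/2$. A \emph{reference operator} at level $s$ has the form
\begin{equation}\label{H}
\cH=-\Delta-1+U-a-w\theta ,
\end{equation}
with the following ingredients.
\begin{itemize}
\item The weight is $w=s(x)\omega(x)$, where $\max(e^{-\tau}s,\eta)\le s(x)\le s$ and $|\nabla s(x)|\le Cs^3$. Between sweeps $s(x)\equiv s$.
\item The noise in the region $\{\sigma\le\nu(y)\}$ is still unrevealed, where $\nu=w-(\eta-\eta^3)\omega$. Its counterterm is
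$a(x)=\int\rd y\int_0^{\nu(y)}\rd\sigma\,\big(B_\sigma\cdot(\Gamma*B_\sigma)\big)(x-y)=O(s^{0.99})$.
\item The potential $U$ is real and continuous, and $|U|\le1$ within distance $4$ of $X$. It is arbitrary elsewhere.
\item The self-energy $\theta$ is a function on $X$ with $|\theta-i/4\pi|\le1/50$. We write $\cI=\im\theta$ and $\gamma=w\cI$.
\end{itemize}
Note that $cw^3\le\nu\le w$. Hence the radius $r_y=r(\nu(y))$ satisfies
\begin{equation}\label{ry}
cw(y)^{0.03}\le r_y\le Cs^\beta\varrho(y)^4,\qquad\mbox{and also}\qquad|\nabla\log w|+|\nabla\log\nu|\le C/\varrho .
\end{equation}

A null vector of $\cH$ vanishes on $X$, and hence everywhere by unique continuation. So $G=\cH^{-1}$ exists. Its kernel is symmetric, and it obeys the Ward identity
\begin{equation}\label{ward}
\im G=G^*\gamma G,\qquad\|\gamma^{1/2}G\gamma^{1/2}\|\le1 .
\end{equation}
Write $\tG(x,y)=G(x,y)-\Gamma(x-y)$, $g_y=G(\cdot,y)$ and $\tg_y=\tG(\cdot,y)$. The norm $\|\cdot\|_q$ is that of $L^q(s\omega\,\rd x)$. On these spaces, $T$, $P$ and $A$ are the operators with kernels $G$, $|G|^2$ and $G^2$ relative to the measure $s\omega\,\rd x$. For real $u$ put
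\begin{align*}
\cE(u)&=\frac12\iint\gamma(x)\gamma(y)|G(x,y)|^2(u(x)-u(y))^2\,\rd x\,\rd y,\\
\cR(u)&=\inf_{v\in H^1(\T)}\int\big(\alpha w\cI^2(u-v)^2+\kappa|\nabla v|^2\big)\rd x .
\end{align*}
The form $\cE$ plays the role of the ladder diagrams. The form $\cR$ describes a diffusion with conductivity $\kappa$.

\begin{definition}
A reference operator is \emph{good} with constant $\sfc$ if

(G1) $|\tG|\le1$ on $X^+\times X^+$, and $\tG(x,x)=\theta(x)$ on $X$;

(G2) $\|\tg_y\|_4^4\le\sfc\,\e^4$ for $y\in X^+$;

(G3) $\|A\|_{2\to2}\le\sfc\,\zeta$;

(G4) $\cE\ge\cR$ for some function $\alpha$ with $1-\sfc\zeta\le\alpha\le1$ and some number $\kappa\in[1,2]$.
\end{definition}

The next five lemmas are proved in Appendix \ref{app}.

\begin{lemma}[Cutoffs]\label{cut}
Suppose the last holes were made in stage $k$. For every $1$-Lipschitz function $f$ there is a smooth $\tilde f$ with $|\tilde f-f|\le Cs_k^{-1/100}$ and $|\nabla\tilde f|+|\nabla^2\tilde f|\le C\log(1/s)$, whose gradient is supported in $X_8$.
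\end{lemma}

\begin{lemma}[Norms]\label{norms}
Suppose $|\tG|\le C$ on $X^+\times X^+$ and $\|\tg_y\|_4\le C\e$ on $X^+$. Then for $y\in X^+$ and $2\le q\le\infty$,
\[
\|g_y\|_2+\|T\|_{2\to q}\le C,\qquad\|T\|_{4/3\to4}\le C\e^{2/3},\qquad\|g_y\,Tf\|_2\le C\e\|f\|_2 .
\]
Within distance $1$ of $X$, the kernel $\tG$ and the map $y\mapsto g_y\in L^2(s\omega)$ are $\frac12$-H\"older with constant $C$. At distance at least $s^2$ from the complement of $X^+$ the same holds with constant $s^{-C}$.
\end{lemma}

\begin{lemma}[Locality]\label{loc}
(a) If $\|g_x\|_2+\|g_y\|_2\le C$ and $|x-y|\ge\ell/10$, then $|G(x,y)|\le\exp(-s^{5/4}|x-y|)$.

(b) Let the reference operators $\cH,\cH'$ coincide within distance $\ell$ of $y$, and let $\|g_y\|_2\le C$. Then $\|g'_y\|_2\le C$. Moreover, $G'(x,y)-G(x,y)$ is negligible whenever $\|g_x\|_2+\|g_x'\|_2\le C$.

(c) If two propagators satisfy $\|g_y\|_2\le C$ on $X^+$ and differ negligibly there, then $\|\tg_y\|_4$, $A$ and $P$ differ negligibly, and $\cE$ differs by a negligible multiple of $\cR$.
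\end{lemma}

By this lemma, modifications of $\cH$ in sets at mutual distance at least $10\ell$ can be analysed one at a time and then superposed.

\begin{lemma}[Matching]\label{match}
Assume the hypotheses of Lemma \ref{norms}.

(a) Replace $\theta$ by $\theta+\phi$, where $\|\phi\|_\infty\le\zeta$ and $\sup_y\|\phi g_y\|_2\le\mu$. Then $G(x,y)$ and $\|\tg_y\|_4$ change by at most $C\mu$, and $A$ changes by at most $C\|\phi\|_\infty$. The forms $\cE$ and $\cR$ change by factors $1+O(\|\phi\|_\infty)$.

(b) If $\|A\|_{2\to2}\le C\zeta$ and $|\tG(x,x)-\theta(x)|\le\mu\le\zeta^2$ on $X$, then some $\phi$ with $\|\phi\|_\infty\le C\mu$ restores the identity $\tG(x,x)=\theta(x)$.
\end{lemma}

\begin{lemma}[Initial operator]\label{init}
At level $s_0$ there is a good operator with no holes and with $U=0$, $\sfc=1$, $\kappa=2$, $|\tG|\le3/4$ and $|\theta-i/4\pi|\le1/100$.
\end{lemma}

\subsection{The two operations}\label{sec:ops}

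{\it Descent.} Cover $\T$ by cubes $Q$ of side comparable to $\ell$, called blocks. Take a subordinate partition of unity $\chi_Q$ with $|\nabla\chi_Q|\le C/\ell$. Divide the blocks into a bounded number of colours, so that blocks of one colour are at distance at least $100\ell$.

A \emph{descent step} treats one colour. With $\chi=\sum\chi_Q$ over that colour, we replace $w$ by $e^{-\tau\chi}w$, reveal the noise between the old and the new $\nu$, and add its field to $U$. We allow a part $\{\upsilon\le f(y,\sigma)\}$ of this noise to be withheld, provided $f\le\sigma$. A sweep consists of one step for each colour.

{\it Repair.} This takes place at the end of stage $k$. Put
\[
L=100pL_{k-1},\quad R=L^{50/b},\quad\sigma_*=R^{-3000/\beta},\quad J=30K^2,\quad\vartheta=L^{-6J},\quad R_1=R\log(1/\vartheta).
\]
By the choice of $K$, $\sigma_*^{-3}\le\zeta^{-1/2}$ at level $s_k$. Let $D$ be a union of at most $p$ balls of radius $L$, of diameter at most $5pL_k$. Let $U_D$ be any real continuous function supported in $D$. Put $d=\dist(\cdot,D)$ and $\varphi=\min(1,\vartheta e^{d/R})$. During stage $k$ we withhold the noise in
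\begin{equation}\label{res}
\mathcal A_D=\big\{y\in X_4,\ \ R+1\le d(y)\le R_1+4R,\ \ \sigma_*\le\sigma\le2\sigma_*,\ \ \upsilon\le\sigma_*\varphi(y)^2\big\}.
\end{equation}
At the end of the stage we make the new hole $\{d\le s_k^{-1/100}\}$, which lowers $\omega$, $w$ and $\nu$. We reveal the noise between the old and the new $\nu$, and the noise in $\mathcal A_D$. The aim is to add both fields, and also $U_D$, to $U$.

\subsection{Structure of the proof}

\begin{theorem}[Descent]\label{desc}
Let $\cH$ be good with $\sfc\le2$. For each block of the given colour there is an event, called success, that holds w.o.p.\ and depends only on $\cH$ and the noise revealed in that block. If all blocks succeed, then $\theta$ can be adjusted so that $\tG'(x,x)=\theta'(x)$ on $X$ and
\begin{gather*}
|U'-U|\le s^{0.3},\qquad|G'-G|\le C\e^{7/4}\quad\mbox{on }X^+\times X^+,\\
\|\tg'_y\|_4^4\le\|\tg_y\|_4^4+C\tau\zeta\e^4,\qquad\|A'\|_{2\to2}\le\|A\|_{2\to2}+C\tau\zeta^2 .
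\end{gather*}
Moreover $\cE'\ge\cR'$, with $1-\alpha'\le e^{-\tau\chi/2}(1-\alpha)+C\tau^2$ and $\kappa'\ge(1-C\tau^2)\kappa$.
\end{theorem}

At the end of a sweep the measure $s\omega$ is multiplied by $e^{-\tau}$. Hence a successful sweep replaces $\sfc$ by $(1-\tau/3)\sfc+C\tau\zeta$. In particular, a stage that starts with $\sfc\le1$ keeps $\sfc\le2$ throughout and ends with $\sfc\le1/2$.

Within a stage, the pointwise changes after level $s'$ add up to less than $(s')^b$. Apply Lemma \ref{loc}(a) at a level $s'$ close to $\rho^{-1/2}$. At the end of stage $k$ we obtain
\begin{equation}\label{far}
|G(x,y)|\le C\rho^{-b/2}\qquad\mbox{for }x,y\in X^+,\quad|x-y|\ge\rho,\quad L_{k-1}\le\rho\le s_k^{-1}.
\end{equation}

\begin{theorem}[Repair]\label{rep}
At level $s=s_k$, let $\cH$ be good with $\sfc\le1/2$ and satisfy \eqref{far}. Consider sets $D$ as above, at mutual distance at least $2L_k$. For each $D$ there is an event, called success, of probability at least $1-s^{40K}$. It depends only on $\cH$, $U_D$ and the noise revealed for that $D$.

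Make all the new holes. For each successful $D$, add $U_D$ and the revealed fields to $U$; for the others add nothing. After an adjustment of $\theta$, the result is good with $\sfc\le1$. Also $\kappa'\ge(1-C\zeta^2)\kappa$, $|G'-G|\le C\zeta^8$ on the new $X^+\times X^+$, and $|U'-U|\le s^{0.3}$ within distance $4$ of the new $X$.
\end{theorem}

The changes of $U$, $\tG$, $\theta$ and $\kappa$ in these two theorems are summable over all levels, with a sum that tends to zero with $\nu_0$. By Lemma \ref{init}, the fixed numerical bounds on these quantities are therefore never violated.

\begin{theorem}[No defects remain]\label{nodef}
For every $\eta\le\nu_0^{20}$, with probability at least $9/10$ there is a good reference operator at level $\eta$ with $\|V-U+a\|_\infty\le2\eta^{5/4}$.
\end{theorem}

We deduce Theorem \ref{nodef} from the other two in Section \ref{sec:stop}. They are proved in Sections \ref{sec:desc} and \ref{sec:rep}. Section \ref{sec:end} derives Theorem \ref{main}.

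The point of the construction is that the reference operator is always good. If the true noise fails in a block, we use a successful sample in its place and record the difference as a defect. The chance of a failure then does not depend on what went wrong earlier.

A defect is inserted later, when it is small compared with the current scale. It may contain arbitrarily narrow resonances. The withheld noise makes every wave that leaves the defect radiate, and the Ward identity then bounds its amplitude.

\section{The stopping rules}\label{sec:stop}

{\it Proof of Theorem \ref{nodef}.} We start from Lemma \ref{init} and maintain the identity
\begin{equation}\label{ledger}
V=U+(\mbox{sum of defects})+(\mbox{field of the unrevealed and the withheld noise}).
\end{equation}
Let $\mathcal D_k$ be the set of integer points within distance $1$ of the support of some defect after stage $k$. Thus $\mathcal D_0=\emptyset$. Stage $k$ follows three rules.

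\begin{enumerate}
\item Split $\mathcal D_{k-1}$ into clusters by joining points at distance at most $3L_k$. A cluster is \emph{small} if it does not contain $p$ points at mutual distances above $L-1$. The defects of a small cluster are supported in a set $D$ as in Section \ref{sec:ops}. Let $U_D$ be their sum, and withhold the noise in $\mathcal A_D$.
\item Perform the descent steps. If a block fails, draw independent copies of its noise until one succeeds, and use that copy. The true field minus the field used is a new defect.
\item Repair all the sets $D$. If a repair succeeds, the defects making up $U_D$ disappear. Otherwise they remain, and the fields revealed for $D$ become defects too.
\end{enumerate}
In the last, incomplete stage only the second rule is applied.

Each region of noise is chosen using only the past, so the unrevealed noise is conditionally a white noise. Theorems \ref{desc} and \ref{rep} therefore apply at every step, and the reference operator stays good.

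Index a descent by its step and block, and a repair by its stage and one point of its cluster. Given the past, the operations of one step fail independently, with the stated probabilities. So the failure indicators are stochastically dominated by independent variables obeying the same bounds.

Call an integer point $x$ \emph{$k$-bad} if one of the following occurs within distance $10pL_k$ of $x$:
\begin{itemize}
\item a failure in stage $k$;
\item $p$ points that are $(k-1)$-bad and lie at mutual distances above $L-1$.
\end{itemize}
No point is $0$-bad. We claim that every point of $\mathcal D_k$ is $k$-bad. This is clear for the defects created, or left unrepaired, by a failure. Otherwise $x$ lies in a cluster that is not small. Starting from $x$, choose points of the cluster one at a time. Each new point is at distance more than $L-1$ from all earlier ones, and at distance at most $L+3L_k$ from one of them. This gives $p$ points as required, and the claim follows by induction.

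Being $k$-bad is an increasing event. It depends only on failures within distance $20pL_k$. Let $q_k$ be the supremum of its probability under the independent variables. At most $L_k^4$ operations of stage $k$ are located in the ball in question, and $L-1>40pL_{k-1}$. Hence
\[
q_k\le L_k^4s_k^{40K}+(L_k^4q_{k-1})^p .
\]
Since $L_k$ is comparable to $L_{k-1}^K$ and $p=3K$, induction gives $q_k\le L_k^{-10K}$.

Let $k$ be the last complete stage. Then $N\le CL_k^K$, so $\mathcal D_k=\emptyset$ with probability tending to one as $\nu_0\to0$. The same is true of the event that nothing fails afterwards.

At level $\eta$ we have $\nu\le\eta^3$, so $a=O(\eta^{2.9})$. By \eqref{r}, the unrevealed field and its gradient have variance $O(\eta^{2.85})$. High moments and Morrey's inequality bound this field by $\eta^{5/4}$ w.o.p. Now use \eqref{ledger}. $\;\;\Box$

\section{Proof of Theorem \ref{desc}}\label{sec:desc}

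\subsection{The flow in one block}

Until Section \ref{sec:comb} we modify a single block $Q$, and $\chi=\chi_Q$. Let $Q^*$ be the concentric cube whose boundary is at distance $2\ell$ from $Q$. The set $X^+$ is the one after reduction of its radius.

For $0\le t\le\tau$ put $w_t=e^{-t\chi}w$. Let $\xi_t$ be the field revealed so far, and keep $\theta$ fixed. This defines $\cH_t$. We omit the index $t$ when no confusion can arise, and mark initial values by $0$.

Let $B_y=B_{\nu_t(y)}(\cdot-y)$. It is supported well inside the ball $\cB_y$ with centre $y$ and radius $\varrho(y)/4$. The martingale $\xi_t$ has covariance rate $\int\chi w(1-f_y)B_y\otimes B_y\,\rd y$, where $f_y\le\nu_t(y)$ is the withheld fraction. By \eqref{ry},
\begin{equation}\label{smear}
\int\chi(y)w(y)B_y(x)\,\rd y=\chi(x)w(x)+O(s^\beta w(x)).
\end{equation}
Consequently, for every function $\Phi$ with values in a Hilbert space,
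\begin{equation}\label{white}
\mbox{the quadratic variation rate of }\int\Phi\,\rd\xi\mbox{ is at most }C\int s\omega\,\|\Phi(x)\|^2\rd x .
\end{equation}

It\^o's formula gives
\begin{equation}\label{ito}
\rd G(x,z)=-\int g_xg_z\,\rd\xi+\cM(g_x,g_z)\,\rd t .
\end{equation}
Here $\cM(\psi,\psi')=\int\chi w\,\cM_y(\psi,\psi')\,\rd y+\int q\psi\psi'$. The function $q=O(s^\beta w)$ is $\theta$ times the error in \eqref{smear}, and $\cM_y$ is the symmetric bilinear form
\[
\cM_y(\psi,\psi')=(1-f_y)\iint B_y(x)B_y(x')G(x,x')\psi(x)\psi'(x')-\int B_y\,(\Gamma*B_y+\theta)\,\psi\psi' .
\]
The first term of $\cM_y$ is an immediate recollision. The second is its counterterm.

Let $\cE^*$ be $\cE$ with both integrations restricted to $Q^*$. Put
\[
\cN(u)=\cE_0^*(u)+\inf_v\int_{Q^*}\big(s\omega(u-v)^2+|\nabla v|^2\big).
\]
We stop the flow when one of the following bounds first fails, where $x,y\in X^+\cap Q^*$:
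\begin{equation}\label{stop}
\begin{gathered}
\|\xi_t\|_\infty<s^{0.3},\qquad|G_t(x,y)-G_0(x,y)|<\e^{7/4},\qquad\|\tg_y\|_4^4<3\e^4,\\
\|A_t-A_0\|+\|P_t-P_0\|<\zeta,\qquad\sup_u\cE_t^*(u)/\cN(u)<2 .
\end{gathered}
\end{equation}
If $x$ or $y$ lies outside $Q^*$, then $G_t(x,y)-G_0(x,y)$ is negligible by Lemma \ref{loc}. So Lemma \ref{norms} holds up to the stopping time. We show that w.o.p.\ all the bounds in \eqref{stop} improve, so that the flow reaches time $\tau$.

By \eqref{ry}, $\xi_t$ and its gradient have variance $O(s^{0.8})$. This improves the first bound.

The estimates below will be proved for fixed points $x,y$. To make them uniform, let $\Xi=\cH_t-\cH_0$, which is supported in $X$, and write
\[
G_t-G_0=-G_0(\Xi-\Xi G_t\Xi)G_0 .
\]
By Lemma \ref{norms} for $G_0$, the difference $G_t-G_0$ is H\"older in each variable on the reduced $X^+$, with constant $s^{-C}$. It therefore suffices to consider a net of $s^{-C}$ points.

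\subsection{Two lemmas}

Define
\[
[\psi]_y^2=\int B_y|\psi|^2+r_y^{-1/2}\iint B_y(x)B_y(x')\frac{|\psi(x)-\psi(x')|^2}{|x-x'|},\qquad[\psi]^2=\int s\omega\,[\psi]_y^2\,\rd y .
\]
We write $\av_y$ for the average over $\cB_y$.

\begin{lemma}\label{M}
Up to the stopping time the following hold.

(a) If $\cH\psi$ is a measure, then $[\psi]_y\le C(\av_y|\psi|^2)^{1/2}+Cr_y^{-9/4}|\cH\psi|(\cB_y)$.

(b) $[g_x]\le C$ for $x\in X^+$, and $[Tf]\le C\|f\|_q$ for $1\le q\le2$.

(c) $|\cM_y(\psi,\psi')|\le C\e^{7/4}[\psi]_y[\psi']_y$ and $|\cM(\psi,\psi')|\le C\e^{7/4}[\psi][\psi']$.
\end{lemma}

{\it Proof.} (a) Subtract from $\psi$ the Dirichlet Green potential of $\cH\psi$ in $\cB_y$. This potential has $L^2(\rd x)$ norm at most $C|\cH\psi|(\cB_y)$, and $[\,\cdot\,]_y\le Cr_y^{-9/4}\|\cdot\|_{L^2(\cB_y)}$ holds for every function. The remainder solves the homogeneous equation. On the inner half of $\cB_y$, its supremum and $\varrho$ times its Lipschitz constant are bounded by its $L^2$ average. Since $r_y\le\varrho^4$, (a) follows.

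(b) Square (a) and integrate against $s\omega$. Use Lemma \ref{norms} and the bound $wr_y^{-9/2}\le1$. This gives the claims for $g_x$ and for $q=2$. Minkowski's inequality gives $q=1$, and we interpolate.

(c) The terms containing $\Gamma$ combine into
\[
-\frac12\iint B_y(x)B_y(x')\Gamma(x-x')\,(\psi(x)-\psi(x'))\,(\psi'(x)-\psi'(x')),
\]
which is at most $r_y^{1/2}[\psi]_y[\psi']_y$ in modulus. In the other terms we have $|\tG(x,x')-\theta(x)|\le\e^{7/4}+Cr_y^{1/2}$. Replacing $\psi'(x')$ by $\psi'(x)$ costs a factor $Cr_y^{3/4}$, and the withheld fraction costs $Cf_y/r_y$. All errors other than $\e^{7/4}$ are $O(s^{\beta/2})=O(\e^{50})$. The same is true of the term with $q$, since $\|\psi\|_2\le C[\psi]$. $\;\;\Box$

\begin{lemma}\label{mart}
Let $M_t=\sum_j\int_0^tM_j\,\rd W_j$, $t\le1$, where the $W_j$ are independent Brownian motions and the $M_j$ are adapted self-adjoint operators. Suppose $\sum M_j^2\le v^2$ and $\tr\sum M_j^2\le s^{-C}v^2$. Then $\sup_t\|M_t\|\le\e^{-1/10}v$ w.o.p.
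\end{lemma}

{\it Proof.} In an eigenbasis of $M$ one checks that $\tr(M^iM_jM^{2n-2-i}M_j)\le\tr(M^{2n-2}M_j^2)$. By It\^o's formula and induction on $n$, $\bE\tr M_t^{2n}\le C_ns^{-C}v^{2n}$. Apply Doob's inequality with large $n$. $\;\;\Box$

\medskip
We also use this lemma for scalar martingales. For complex symmetric kernels we apply it to the real and imaginary parts.

\subsection{The bounds on $G$, $A$, $P$ and $\|\tg_y\|_4$}

{\it Pointwise bound.} The drift in \eqref{ito} is $O(\e^{7/4})$ by Lemma \ref{M}. By \eqref{white}, the part $\tg_x\tg_z$ of the integrand contributes $C\e^4$ to the quadratic variation rate. The parts containing $\Gamma$ are supported within distance $1$ of $x$ or $z$. They contribute at most $C\sup wr_y^{-6}\le Cs^{0.8}$. Hence w.o.p.
\[
|G_t-G_0|\le C\e^{1.9}+C\tau\e^{7/4}.
\]

{\it The operators $A$ and $P$.} Up to negligible errors we may restrict their kernels to $Q^*\times Q^*$. The coefficient of $\rd\xi(x)$ in $\rd A$ is the operator $f\mapsto-2g_xT(g_xf)$. For $P$ it is a sum of two similar terms with complex conjugates. By Lemma \ref{norms},
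\[
\int s\omega(x)\,\|g_xT(g_xf)\|_2^2\,\rd x\le C\e^2\int s\omega(x)\,\|g_xf\|_2^2\,\rd x\le C\e^2\|f\|_2^2 .
\]
The trace condition of Lemma \ref{mart} follows from the pointwise variance bound above. So both martingale parts have norm at most $C\e^{0.9}$ w.o.p.

The drift of $A$ has two parts. The first has kernel $2G(x,z)\cM(g_x,g_z)$. Its norm is $O(\e^{7/4})$ by Lemma \ref{M} and the Schur test. The second is the bilinear form
\[
(f,f')\mapsto\int\chi w(1-f_y)\iint B_y(x)B_y(x')\,\Lambda_f(x,x')\Lambda_{f'}(x,x')\,\rd y,\qquad\Lambda_f(x,x')=\int s\omega\,fg_xg_{x'} .
\]
Since $|\Lambda_f(x,x')-Af(x)|\le Cr_y^{1/2}\|fg_x\|_2$, its norm is at most $C(\|A\|+s^{\beta/2})^2$. The drift of $P$ is bounded by $C$, by the Schur test. Thus w.o.p.
\begin{equation}\label{AP}
\|A_t-A_0\|\le C\tau\zeta^2,\qquad\|P_t-P_0\|\le C\tau .
\end{equation}

{\it The $L^4$ norm.} We first claim that
\begin{equation}\label{P}
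\langle\rho,P_t\rho\rangle\le C\zeta\|\rho\|_2^2+Cs^{1/3}\|\rho\|_{6/5}^2\qquad\mbox{for }\rho\ge0 .
\end{equation}
By \eqref{stop} it suffices to treat $t=0$. As the weights are comparable and the kernel is positive, we may use $w$ in place of $s\omega$. By \eqref{ward} and (G1), $\int|G(x,y)|^2\gamma(y)\rd y=\cI(x)$. Hence
\[
\iint w(x)\rho(x)\,|G(x,y)|^2\,w(y)\rho(y)=\int w\rho^2-\cE(\rho/\cI)\le\int w\rho^2-\cR(\rho/\cI).
\]
Since $X_1$ fills most of $\T$ and $N\ge s^{-1}$, Sobolev's inequality gives
$\|v\|_{L^6(\rd x)}^2\le C\int(|\nabla v|^2+wv^2)$. Expanding the square in $\cR$, we get
\[
\cR(\rho/\cI)\ge(1-2\zeta)\int w\rho^2-C\|w\rho\|_{L^{6/5}(\rd x)}^2 .
\]
This proves \eqref{P}. It is here that the dimension is essential.

Now fix $y$. Write $g=g_y$, $\tg=\tg_y$ and $F=|\tg|^2\overline{\tg}$, so that $\|F\|_{4/3}\le C\e^3$. The martingale part of $\rd\|\tg\|_4^4$ is $-4\re\int g\,TF\,\rd\xi$. Lemma \ref{norms} gives
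\[
\|g\,TF\|_2\le\|\tg\|_4\|TF\|_4+Cs^{1/2}\|TF\|_\infty\le C\e^{14/3}.
\]
The drift coming from $\cM$ is at most $C\e^{7/4}[TF][g]\le C\e^{19/4}$.

By \eqref{white}, the It\^o correction is at most $C\langle|\tg|^2,P|g|^2\rangle$. The singular part of $g$ contributes $O(s)$ to this. The rest is at most $C\zeta\e^4$ by \eqref{P}. Hence w.o.p.\ $\|\tg\|_4^4$ increases by at most $C\tau\zeta\e^4$.

\subsection{The Dirichlet form}

Here the error must be small relative to the form itself, since the form is small on slowly varying functions. In this subsection $a$ and $a'$ are points, integrated over $Q^*$, and we write $u_a=u(a)$. Put
\[
F_j(x)=\int\gamma_a|G(x,a)|^2(u_a-u_x)^j\,\rd a,\qquad
\Theta_a(x)=\int\gamma_{a'}G(x,a')\overline{G(a,a')}\,(u_a-u_{a'})\,\rd a' .
\]
The function $\Theta_a$ is $T$ applied to a function of squared norm at most $CF_2(a)$. Also $\int_{Q^*}\gamma F_2=2\cE^*(u)$. We will show that w.o.p., for all $u$ and all times up to the stopping time,
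\begin{equation}\label{drift}
\cE_t^*(u)=\cE^*_0(u)-\int_0^t\!\!\int\chi wF_1^2\,\rd x\,\rd t'+O(\tau^2)\,\cN(u).
\end{equation}

Let $\mathcal V$ be the span of the cosine modes of $Q^*$ with frequency at most $1$. Its dimension is at most $C\ell^3$. Every $u$ can be written as $f+v$, with $v\in\mathcal V$ and
\begin{equation}\label{split}
\|f\|_2^2+\int_{Q^*}|\nabla v|^2\le C\cN(u).
\end{equation}
To see this, move the high modes of a minimizer $v$ into $f$. We also have $\cN(f)\le C\|f\|_2^2$, and hence $\cN(v)\le C\cN(u)$.

{\it The drift.} Let $c_y=\av_yu$, and put $n_y^2=\int\gamma_a(u_a-c_y)^2[g_a]_y^2\,\rd a$. By Lemma \ref{M}(a),
\[
n_y^2\le C\av_yF_2+C\av_y(u-c_y)^2 .
\]
Poincar\'e's inequality and \eqref{split} then give
\begin{equation}\label{ny}
\int\chi w\,n_y^2\,\rd y\le C\cN(u).
\end{equation}

The drift of $\cE^*$ has three parts. The change of the weights gives $-\int\chi\gamma F_2$.

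For the part coming from $\cM_y$, write one factor $u_a-u_{a'}$ as $(u_a-c_y)-(u_{a'}-c_y)$. By symmetry this part equals
\[
2\re\int\chi w\int\gamma_a(u_a-c_y)\,\cM_y(g_a,\Theta_a)\,\rd a\,\rd y=O(\e^{7/4})\cN(u),
\]
where we used Lemma \ref{M} and \eqref{ny}. The term with $q(x)$ is treated in the same way, with $u_x$ in place of $c_y$.

For the It\^o correction, let $\Psi_j(x)=(u-c_y)^jg_x$, regarded as a vector in $L^2(Q^*,\gamma)$. The correction is
\[
\int\chi w(1-f_y)\iint B_y(x)B_y(x')\,\Upsilon(x,x')\,\rd y,
\]
where
\[
\Upsilon(x,x')=\langle\Psi_1(x'),\Psi_1(x)\rangle\langle\Psi_0(x'),\Psi_0(x)\rangle-\langle\Psi_0(x'),\Psi_1(x)\rangle^2 .
\]
We have $\|\Psi_0\|\le C$ and $\|\Psi_0(x)-\Psi_0(x')\|\le Cr_y^{1/2}$. The $B_y$-averages of $\|\Psi_1(x)\|^2$ and $\|\Psi_1(x)-\Psi_1(x')\|^2$ are at most $n_y^2$ and $Cr_y^{3/2}n_y^2$. So replacing $x'$ by $x$ costs $O(s^{\beta/2})\cN(u)$.

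On the diagonal, $\Upsilon(x,x)=F_0F_2-F_1^2$. By \eqref{ward} and \eqref{stop}, $F_0=\cI+O(\e^{7/4})$ near $Q$. Using \eqref{smear}, we see that the terms with $F_2$ cancel. The total drift is
\[
-\int\chi wF_1^2+O(\e^{7/4})\cN(u).
\]

{\it The martingale.} Let $M_t(u,u')$ be the martingale part of the polarized form. By symmetry, the coefficient of $\rd\xi(x)$ is
\[
-2\re\int\gamma_a(u'_a-c)\,G(a,x)\Theta_a(x)\,\rd a ,
\]
for any constant $c$. Split $u'=f'+v'$ as in \eqref{split}, and let $c$ be the mean of $v'$. By Sobolev's inequality on the cube, $\|v'-c\|_6\le Cs^{1/6}\cN(u')^{1/2}$.

Let $h_x(a)=G(a,x)\Theta_a(x)$. The coefficient is then at most
\[
C\cN(u')^{1/2}\big(\|h_x\|_2+s^{1/6}\|h_x\|_{6/5}\big).
\]
Integrating first in $x$ and using the last bound of Lemma \ref{norms}, we find $\int s\omega\|h_x\|_2^2\le C\e^2\cE^*(u)$. The Schwarz inequality in $a$ gives $\int s\omega\|h_x\|_1^2\le C\cE^*(u)$. The same bound follows for $\|h_x\|_{6/5}$.

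Regard $M$ as an operator on the Hilbert space of functions modulo constants, with squared norm $\cN$. By \eqref{white} we have shown that $\sum M_j^2\le C\e^2$. Let $\Pi$ be the orthogonal projection onto $\mathcal V$. Lemma \ref{mart} applies to $\Pi M+M\Pi$. Hence w.o.p.
\[
|M_t(v,u')|\le C\e^{0.9}\cN(v)^{1/2}\cN(u')^{1/2}\qquad\mbox{for all }v\in\mathcal V\mbox{ and all }u'.
\]

Since $M(u,u)=M(f,f)+M(v,2f+v)$, it remains to bound $M(f,f)$. Write
\[
\cE^*(f)=\int\gamma F_0f^2-\iint\gamma_a\gamma_{a'}|G(a,a')|^2f_af_{a'} .
\]
The martingale part of the kernel in the second term was bounded by $C\e^{0.9}$ in the proof of \eqref{AP}.

For the first term, $F_0(a)$ equals $\im\tG(a,a)$ minus an integral over the complement of $Q^*$. The change and the drift of that integral are negligible, by Lemma \ref{loc}. The change and the drift of $\tG(a,a)$ are $O(\e^{7/4})$. So the martingale part of $F_0$ is uniformly $O(\e^{7/4})$.

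The factors $\gamma_t/(s\omega)$ are deterministic and have bounded time derivatives. Integration by parts in time therefore gives $|M_t(f,f)|\le C\e^{0.9}\|f\|_2^2$. As $\e^{0.9}\le\tau^2$, this proves \eqref{drift}.

Since $F_1^2\le F_0F_2$, \eqref{drift} implies $|\cE_t^*-\cE_0^*|\le C\tau\cN$. This improves the last bound in \eqref{stop}. Next, $\cE^*(u,\phi)=-\int\gamma F_1\phi$ and $\cN(\phi)\le C\|\phi\|_2^2$. Hence $F_1$ changes by at most $C\tau\cN(u)^{1/2}$ in $L^2(s\omega)$. We conclude that
\begin{equation}\label{euler}
\cE_\tau^*(u)\ge\cE^*_0(u)-\tau\int\chi w_0F_{1,0}^2-C\tau^2\cN(u).
\end{equation}
Success of the block is the event that all the estimates above hold up to time $\tau$.

\subsection{Combining the blocks}\label{sec:comb}

Now modify all blocks of one colour, and let $\chi$ be the sum of their cutoffs. The cubes $Q^*$ are far apart. By Lemma \ref{loc}, the bounds on $G$, $\|\tg_y\|_4$ and $A$ carry over. The forms $\cN$ of the blocks add up to at most $C(\cE+\cR)\le C\cE$. So \eqref{euler} gives
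\[
\cE'(u)\ge\cE(u)-\tau\int\chi wF_1^2-C\tau^2\cE(u),
\]
where $F_1$ is now defined by integration over all of $\T$.

Put $\phi=\tau\chi F_1/\cI$. Then $\cE(\phi)\le C\tau^2\cE(u)$ and $\cE(u,\phi)=-\tau\int\chi wF_1^2$. Also $\cE(u+\phi)\ge\cE(u)/2$. Therefore
\[
\cE'(u)\ge(1-C\tau^2)\Big(\cE(u+\phi)+\int\frac{w\cI^2\phi^2}{\tau\chi}\Big).
\]
Insert $\cE\ge\cR$ and use the pointwise inequality
\[
\alpha(u+\phi-v)^2+\frac{\phi^2}{\tau\chi}\ge\frac{\alpha}{1+\alpha\tau\chi}(u-v)^2 .
\]
Since $w\ge(1+\tau\chi)w'$, we obtain $\cE'\ge\cR'$ with
\[
\kappa'=(1-C\tau^2)\kappa,\qquad\alpha'=(1-C\tau^2)\,\frac{\alpha(1+\tau\chi)}{1+\alpha\tau\chi}.
\]
These are the claimed values. Finally $|\tG'(x,x)-\theta(x)|\le2\e^{7/4}$. Lemma \ref{match} restores the matching, with errors that fit into the stated bounds. $\;\;\Box$

\section{Proof of Theorem \ref{rep}}\label{sec:rep}

We first treat a single set $D$. Until Section \ref{sec:surg}, the sets $X$, $X_j$ and $X^+$ refer to the old holes.

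\subsection{Making the hole}

Let $Z=\{d\le s^{-1/100}+2\}$, so that $|Z|\le Cs^{-0.03}$. Let $\cH_1$ be obtained from $\cH$ by lowering $w$ and $\nu$ and adding the noise between the old and the new $\nu$. That field is bounded by $s^{0.3}/2$ w.o.p. On this event $\cH_1-\cH$ is a function of size $O(s^{0.3})$ supported in $Z\cap X$.

The Neumann series gives, on $X^+\times X^+$,
\begin{equation}\label{k1}
|G_1(x,y)-G(x,y)|\le\sk_1(x)\sk_1(y),\qquad\sk_1(x)=Cs^{0.15}\|g_x\|_{L^2(Z\cap X,\rd x)} .
\end{equation}
Here $\|\sk_1\|_2+\|\sk_1\|_\infty\le s^{0.1}$. The same bound holds if no noise is added. In particular $\tG_1$ is bounded on $X^+\times X^+$, and $G_1$ satisfies \eqref{far}. From now on $\gamma$ is the new absorber, which vanishes in the hole. We write $\|\psi\|_\gamma^2=\int\gamma|\psi|^2$.

By Lemma \ref{cut}, for $0\le t\le R_1+6R$ there is a cutoff $\chi_t$ equal to $0$ on $\{d\le t\}$ and to $1$ on $\{d\ge t+L\}$. Its first two derivatives are bounded, and $S_t=\operatorname{supp}\nabla\chi_t\subset X_8$. If $\cH_1\psi=0$ on $\{d>t\}$, then $\chi_t\psi=G_1[\cH_1,\chi_t]\psi$. Integrating by parts, we get for $x\in X^+$
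\begin{equation}\label{repr}
|\chi_t\psi(x)|\le C\sup_{S_t}|\psi|\int_{S_t}\big(|G_1(x,y)|+|\nabla_yG_1(x,y)|\big)\rd y\le R^4\sup_{S_t}|\psi| .
\end{equation}
The same holds for a cutoff to a ball of radius at most $2R$ in which $\cH_1\psi=0$.

Let $\xi$ be the field of the withheld noise \eqref{res}. By \eqref{r}, $|\xi|\le\sigma_*^{0.9}\varphi$ w.o.p. Put $G_\xi=(\cH_1+\xi)^{-1}$. The Neumann series shows that $G_\xi-G_1$ is bounded on $X^+\times X^+$. The shell $S_{\rm out}=S_{R_1+5R}$ lies outside the support of $\xi$, and $\varphi=1$ on it.

\subsection{Waves that leave the defect must radiate}

\begin{lemma}\label{rad}
Condition on $\cH_1$. W.o.p., every $\phi\in L^2(S_L,\rd x)$ satisfies
\[
\sup_{S_{\rm out}}|G_\xi\phi|\le C\sigma_*^{-2}\|G_\xi\phi\|_\gamma+s^{55K}\|\phi\| .
\]
\end{lemma}

{\it Proof. Step 1: reduction to finite dimension.} For $1\le j\le J$, consider the map $\phi\mapsto[\cH_1,\chi_{(2j+1)L}]G_1\phi$ from $L^2(S_{(2j-1)L})$ to $L^2(S_{(2j+1)L})$. Its kernel is bounded, so its Hilbert--Schmidt norm is at most $CL^3$. Its singular value of index $L^9$ is thus at most $L^{-1}$.

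Let $\phi_J$ be the image of $\phi$ under the product of these $J$ maps. By the multiplicative inequality for singular values, there is a space $\mathcal F$ of dimension at most $L^{10}$ such that
\[
\phi_J=\phi'+\phi'',\qquad\phi'\in\mathcal F,\qquad\|\phi'\|\le L^{4J}\|\phi\|,\qquad\|\phi''\|\le L^{-J}\|\phi\| .
\]
The space $\mathcal F$ does not depend on $\xi$.

The function $G_1(\phi-\phi_J)$ is supported in $\{d\le(2J+2)L\}$, where $\xi$ and $\gamma$ vanish. So $G_\xi\phi=G_\xi\phi_J$ outside that set. Since $L^{-J}\le s^{80K}$, the contribution of $\phi''$ is harmless.

For $\phi\in\mathcal F$ put $g=G_1\phi$ and $g'=G_\xi\phi=g-G_1\xi g'$. Define the seminorm
\[
m(\phi)=\sup\{\varphi(x)|g(x)|:\ x\in X_2,\ R\le d(x)\le R_1+6R\}.
\]
On the event $|\xi|\le\sigma_*^{0.9}\varphi$, the Neumann series and the shell $S_{\rm out}$ give
\begin{equation}\label{gg}
|g'-g|\le R^5\sigma_*^{0.9}m(\phi)\ \mbox{ on }X^+,\qquad\|g'\|_\gamma\le R^5m(\phi).
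\end{equation}
It is therefore enough to prove that w.o.p.
\begin{equation}\label{goal}
\|g'\|_\gamma\ge\sigma_*^2\qquad\mbox{for all }\phi\in\mathcal F\mbox{ with }m(\phi)=1\mbox{ and }R^2\vartheta\|\phi\|\le1 .
\end{equation}
Indeed, this gives $m(\phi)\le\sigma_*^{-2}\|g'\|_\gamma+R^2\vartheta\|\phi\|$ on all of $\mathcal F$, and $\vartheta L^{4J}=L^{-2J}$.

{\it Step 2: many points of large amplitude.} Fix $\phi$ as in \eqref{goal}. Where $d\le3R$ we have $\varphi|g|\le C\vartheta L^{3/2}\|\phi\|<1/2$, so the supremum $m(\phi)$ is attained further out. If it is attained where $d\ge R_1+2R$, apply \eqref{repr} with $t=R_1$. In all cases there is $x_0\in X_2$ with
\[
3R\le d(x_0)\le R_1+2R,\qquad\varphi(x_0)|g(x_0)|\ge R^{-4}.
\]

Let $n=\lfloor L^{11}\rfloor$ and $\rho=L^{30/b}$, so that $n\rho\le R$. For $j=1,\dots,n$, apply \eqref{repr} to the ball with centre $x_0$ and radius $j\rho$. We obtain points $x_j\in X_8$, at mutual distances at least $\rho/2$, with $\varphi(x_j)|g(x_j)|\ge cR^{-8}$. Near $x_j$ we have $\varphi|\nabla g|\le C$. So $g$ is nearly constant, in the relative sense, within distance $2R^{-10}$ of $x_j$.

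{\it Step 3: a small ball estimate.} Let $Y=\im G_1$, and put
\[
Z_i=(Y\phi)(x_i)-\int Y(x_i,x)\xi(x)g(x)\,\rd x .
\]
By \eqref{ward}, $|Y(\phi-\xi g')(x_i)|\le C\|g'\|_\gamma$. By \eqref{gg}, it follows that
\begin{equation}\label{Zi}
|Z_i|\le C\|g'\|_\gamma+\sigma_*^{1.7}.
\end{equation}

Let $\mathcal A_j$ be the part of $\mathcal A_D$ where $|y-x_j|\le R^{-10}$. The variables $t_j=W(\mathcal A_j)/|\mathcal A_j|^{1/2}$ are independent standard Gaussians. We can write $\xi=\sum t_j\xi_j+\xi'$, with $\xi'$ independent of them. Each $\xi_j$ is nonnegative and supported within $2R^{-10}$ of $x_j$, and
\[
\int\xi_j=|\mathcal A_j|^{1/2}\ge c\sigma_*\varphi(x_j)R^{-15}.
\]

Given $\xi'$, the real numbers $\re\big(Z_i\,\overline{g(x_i)}/|g(x_i)|\big)$ are affine functions of $(t_j)$. Put $a_j=|g(x_j)|\int\xi_j$, so that $a_j\ge\sigma_*R^{-24}$. Consider column $j$ of the Jacobian matrix. Its diagonal entry has modulus at least $ca_j$, because $Y(x_j,x)\ge c$ for $x$ near $x_j$. By \eqref{far}, the moduli of its other entries add up to at most $Cn\rho^{-b/2}a_j\le CL^{-4}a_j$. So the determinant has modulus at least $\prod(ca_j/2)$. Consequently
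\[
\bP\big(\max_i|Z_i|\le\sigma_*^{3/2}\big)\le(CR^{24}\sigma_*^{1/2})^n\le\sigma_*^{n/3}.
\]

In the norm $m(\phi)+R^2\vartheta\|\phi\|$, the set of $\phi$ in \eqref{goal} has a $\sigma_*^2$-net with at most $(C/\sigma_*^2)^{2L^{10}}$ points. By a union bound and \eqref{Zi}, w.o.p.\ $\|g'\|_\gamma\ge c\sigma_*^{3/2}$ on the whole net. The second bound in \eqref{gg} extends this to \eqref{goal}. $\;\;\Box$

\subsection{Inserting the defect}

Let $\cH_2=\cH_1+\xi+U_D$. Let $S$ be the $2$-neighbourhood of $S_L$. We need a crude bound on $G_2$.

\begin{lemma}\label{weg}
With probability at least $1-s^{45K}$, $\|1_SG_21_S\|\le s^{-50K}$.
\end{lemma}

{\it Proof.} We use the following estimate \cite[Lemma 3.1]{AENSS}. If $\mathsf A$ is maximally dissipative and $M_1,M_2$ are Hilbert--Schmidt, then the boundary values satisfy
\[
\big|\{t\in\R:\|M_1(\mathsf A+t)^{-1}M_2\|_{HS}>z\}\big|\le C\|M_1\|_{HS}\|M_2\|_{HS}/z .
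\]

In making the hole we revealed the noise with $\sigma\le\nu$ and $y$ in the $2$-neighbourhood of $S$. There $\nu$ is constant and at least $cs^3$. The component of this noise along the constant function contributes a potential $t\mathsf b$. Here $0\le\mathsf b\le1$, $\mathsf b=1$ within distance $1$ of $S$, and $t$ is a centred Gaussian of variance at most $s$ and density at most $s^{-2}$.

Condition on all other noise. W.o.p.\ the remaining potential is bounded near $S$. Write $\cH_2=\cH_\circ+t\mathsf b$ and $F=(\cH_\circ-i\mathsf b)^{-1}$. Then
\[
G_2=F-(t+i)F\mathsf bF+(t+i)^2F\mathsf b^{1/2}M(t)\mathsf b^{1/2}F,\qquad M(t)=\mathsf b^{1/2}G_2\mathsf b^{1/2}.
\]
The family $M(t)$ satisfies the resolvent identity, and $\|M(t)\|\le1/|\im t|$ for $\im t<0$. On the orthogonal complement of its kernel it is therefore, up to sign, the resolvent of a maximally dissipative operator.

Since $\|\mathsf b^{1/2}F\mathsf b^{1/2}\|\le1$, interior regularity gives $\sup_S|F\mathsf b^{1/2}h|\le C\|h\|$. Hence $1_SF\mathsf b^{1/2}$ and its transpose have Hilbert--Schmidt norm at most $CL^{3/2}$. The quoted estimate completes the proof. $\;\;\Box$

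\medskip
Success of the repair means that the two field bounds above and the conclusions of Lemmas \ref{rad} and \ref{weg} all hold. Assume this.

Fix $y\in S_{\rm out}$. Put $\psi=G_2(\cdot,y)$, $\psi^0=G_\xi(\cdot,y)$ and $g=\psi-\psi^0$. Since $U_D$ vanishes on the support of $\chi_L$,
\[
\psi=\chi_L\psi^0-G_2[\cH_1,\chi_L]\psi^0,\qquad\chi_Lg=G_\xi\phi\quad\mbox{with }\phi=[\cH_1,\chi_L]g .
\]
The first identity, Lemma \ref{weg} and interior regularity give $\|\phi\|\le s^{-51K}$. Lemma \ref{rad} then gives
\[
\sup_{S_{\rm out}}|g|\le C\sigma_*^{-2}\|g\|_\gamma+1 .
\]
On the other hand $U_D$ is real, so \eqref{ward} holds for $G_2$. It yields
\[
\|g\|_\gamma^2\le2\|\psi\|_\gamma^2+2\|\psi^0\|_\gamma^2\le C+2|g(y)| .
\]
Together these inequalities give $\sup_{S_{\rm out}}|g|\le C\sigma_*^{-4}$. This bound does not depend on $U_D$.

Thus $|G_2-G_1|\le C\sigma_*^{-4}$ on $S_{\rm out}\times S_{\rm out}$. Outside the supports of $\xi$ and $U_D$, this difference solves the homogeneous equation for $\cH_1$ in each variable. Apply the first inequality of \eqref{repr} in both variables. For $x,y$ in the new $X^+$ we get
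\[
|G_2(x,y)-G_1(x,y)|\le\sk_2(x)\sk_2(y),\qquad\sk_2(x)=C\sigma_*^{-2}\int_{\dist(z,S_{\rm out})\le1}|G_1(x,z)|\,\rd z .
\]
The new $X^+$ is at distance at least $s^{-1/100}/2$ from $S_{\rm out}$. By \eqref{far}, $|G_1(x,z)|\le C\zeta^5$ in this integral.

Put $\sk=\sk_1+\sk_2$, and recall that $\sigma_*^{-3}\le\zeta^{-1/2}$. Let $G'$ be the new propagator. Whether or not the repair succeeds, we have on the new $X^+$
\begin{equation}\label{kk}
|G'-G|\le\sk\otimes\sk,\qquad\|\sk\|_\infty\le\zeta^4,\qquad\|\sk\|_2\le\zeta^{-1/2},\qquad\|\sk\|_4\le\zeta^{-1/2}\e .
\end{equation}
The norms here use the new weight. By Lemma \ref{loc}, $\sk$ decays exponentially beyond distance $2\ell$ from $D$.

\subsection{The new operator is good}\label{sec:surg}

We now superpose all the sets $D$, using Lemma \ref{loc}. Around each $D$ take a cube of side $20pL_k$, or the whole torus if that is smaller. These cubes have bounded overlap. Below, $\bar v$ is the mean of $v$ over such a cube. We use Sobolev's inequality in each cube and sum over the cubes.

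Lowering the weight can only decrease $\|\tg_y\|_4$ and $\|A\|$. By \eqref{kk}, $G$ changes pointwise by at most $2\zeta^8$, and $\|\tg_y\|_4$ grows by at most $2\zeta^3\e$. By the Schur test, $\|A\|$ grows by at most $C\zeta^3$.

{\it The change of weight in $\cE$.} Keep the old kernel for the moment, and let $Z$ be the union of the sets $Z$ of all the repairs. Let $\cE_{\rm out}$ be $\cE$ restricted to $Z^c\times Z^c$. Let $\cR_{\rm out}$ be $\cR$ with its first term restricted to $Z^c$.

Given $u$, let $v$ be a minimizer for $\cR_{\rm out}(u)$. Put $\tilde u=u$ on $Z^c$ and $\tilde u=v$ on $Z$. With the old $\gamma$, define
\[
\mathcal J=\int_Z\gamma(x)\int|G(x,y)|^2\gamma(y)\,(v(x)-\tilde u(y))^2\,\rd y\,\rd x .
\]
For one repair, the function $h(y)=\int_Z\gamma(x)|G(x,y)|^2\rd x$ satisfies $\|h\|_\infty+\|h\|_1\le s^{0.9}$. Write
\[
v(x)-\tilde u(y)=(v(x)-\bar v)-(v(y)-\bar v)-(\tilde u(y)-v(y)).
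\]
H\"older's and Sobolev's inequalities then give $\mathcal J\le Cs^{0.9}\cR_{\rm out}(u)$. By (G4),
\[
\cE_{\rm out}(u)\ge\cE(\tilde u)-\mathcal J\ge(1-Cs^{0.9})\cR_{\rm out}(u).
\]

The form with the new weight $\gamma'$ also contains the pairs with one point in $Z$. For $x\in Z\cap X$ we have $\int_{Z^c}|G(x,y)|^2\gamma(y)\rd y\ge\cI(x)-s^{0.9}$. So these pairs contribute at least
\[
(1-Cs^{0.4})\int_Z\gamma'\cI\,(u-v)^2-s^{-0.4}\mathcal J .
\]
Hence the form with the new weight and the old kernel is at least $(1-Cs^{0.4})\cR'(u)$. Here $\cR'$ has the new weight and the old $\alpha$ and $\kappa$.

{\it The change of kernel in $\cE$.} By \eqref{kk}, $|G'|^2\ge(1-\zeta^2)|G|^2-\zeta^{-2}\sk^2\otimes\sk^2$. For any $v$, the last term costs at most
\[
C\zeta^{-3}\int w'\sk^2(u-\bar v)^2\le C\zeta^{-3}\Big(\zeta^8\|u-v\|_2^2+s^{1/3}\|\sk\|_3^2\int|\nabla v|^2\Big).
\]
Therefore $\cE'\ge(1-C\zeta^2)\cR'$.

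{\it The self-energy.} Let $\phi(x)=\tG'(x,x)-\theta(x)$. Up to negligible terms, $|\phi|\le\sk^2$ near each $D$. Hence $\|\phi\|_\infty\le2\zeta^8$, and $\|\sk^2\|_4\le\zeta^3\e$. It follows that $\|\phi g'_y\|_2\le C\e^2$.

Replace $\theta$ by $\theta+\phi$. By Lemma \ref{match}(a), the remaining mismatch is $O(\e^2)$, and Lemma \ref{match}(b) removes it. In total $\sfc$ has grown by $O(\zeta)$, and $\kappa$ has lost a factor $1-O(\zeta^2)$. $\;\;\Box$

\section{From the reference operator to the spectrum}\label{sec:end}

{\it Proof of Theorem \ref{main}.} In $\R^3$, let $\mathsf g_z=(H-z)^{-1}\delta_0$. By interior regularity, $\mathsf g_i\in L^2$ and $\bE\|\mathsf g_i\|^2<\infty$. The function
\[
\im(H-z)^{-1}(0,0)=\im z\,\|\mathsf g_z\|^2
\]
is the Poisson integral of $1+E^2$ times the spectral measure of $\mathsf g_i$. Hence, for almost every $E$, it has a finite boundary value almost surely, and
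\begin{equation}\label{dos}
\sup_{0<\eta\le1}\ \eta\,\bE\|\mathsf g_{E+i\eta}\|^2<\infty .
\end{equation}
Fix such an $E\in I$ and rescale it to $1$. From now on constants may depend on $E$ and $\lambda$. We will show that, for all small $\eta'$ and with $z=1+i\eta'$,
\begin{equation}\label{two}
\bP\big(\eta'\|\mathsf g_z\|^2\ge c\big)\ge c,\qquad\eta'\,\bE\int|\mathsf g_z(x)|^2\min(1,\eta'|x|^2)\,\rd x\ge c .
\end{equation}

Let $\delta_1$ be a small constant, chosen below. Put $\eta=\eta'/\delta_1$ and $\eta''=\sqrt{\delta_1}\,\eta$.

{\it Comparison with the torus.} Couple the potentials on $\R^3$ and $\T$ so that they agree for $|x|\le N/3$. With probability tending to one, the potential on $\T$ is bounded by $N^{1/2}$. Let $\chi$ be a cutoff to $|x|\le N/4$ on scale $N$. On that event, Caccioppoli's inequality gives $\|[\Delta,\chi]\mathsf g_z\|\le CN^{-3/4}\|\mathsf g_z\|$. Hence
\begin{equation}\label{tor}
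\|\mathsf g_z^{\T}-\chi\mathsf g_z\|=o(1)\,\|\mathsf g_z\|\qquad\mbox{as }\eta\to0 .
\end{equation}
The same holds with $\eta''$ in place of $\eta'$.

Let $\cH$ be the operator of Theorem \ref{nodef}. Write $\cH=H'-1-w\theta$, where $H'$ is self-adjoint and $\|H'-H^\T\|=o(\eta')$. Use \eqref{dos}, \eqref{tor}, stationarity and Markov's inequality. With probability at least $1/2$, all the events just mentioned hold, and
\[
\mathsf n:=\tr\im(H'-1-i\eta'')^{-1}\le CN^3 .
\]
The constant does not depend on $\delta_1$. We work on this event.

{\it Adding a uniform absorber.} Let $\Pi=1(|H'-1|\le\eta'')$ and $\bar\Pi=1-\Pi$. Put
\[
G_1=(\cH-i\eta'\bar\Pi)^{-1},\qquad G_2=(\cH-i\eta')^{-1}.
\]
Let $\hat T,\hat T_1,\hat T_2$ be $G,G_1,G_2$ multiplied by $\gamma^{1/2}$ on both sides. These are contractions.

The difference $\hat T_1-\hat T_2$ has rank at most $\tr\Pi\le2\eta''\mathsf n$. Next, $\hat T_1-\hat T=i\eta'\gamma^{1/2}G_1\bar\Pi G\gamma^{1/2}$, and
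\[
\bar\Pi G\gamma^{1/2}=(H'-1)^{-1}\bar\Pi\,(\gamma^{1/2}+w\theta G\gamma^{1/2}).
\]
The last bracket has norm at most $C\eta^{1/2}$. A similar formula holds for $\gamma^{1/2}G_1\bar\Pi$. Since $\|(H'-1)^{-2}\bar\Pi\|_{HS}^2\le2(\eta'')^{-3}\mathsf n$, we get
\begin{equation}\label{HS}
\|\hat T-\hat T_2\|_{HS}^2\le C\big(\eta''+\eta^2(\eta')^2(\eta'')^{-3}\big)\mathsf n\le C\sqrt{\delta_1}\,\eta N^3 .
\end{equation}

Let $\mathsf R=(H^\T-z)^{-1}$. We have $G_2=(1+G_2\Theta)\mathsf R$, where $\Theta=w\theta+H^\T-H'$ is a multiplication operator. Moreover $\|\gamma^{1/2}(1+G_2\Theta)\|\le C\eta^{1/2}$. For every bounded function $u$, it follows that
\begin{equation}\label{cmp}
\|\gamma^{1/2}G_2\delta_x\|\le C\eta^{1/2}\|\mathsf R\delta_x\|,\qquad\|[\hat T_2,u]\|_{HS}\le C\eta\,\|[\mathsf R,u]\|_{HS}.
\end{equation}
The second bound uses $[G_2,u]=(1+G_2\Theta)[\mathsf R,u](1+\Theta G_2)$.

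{\it Proof of \eqref{two}.} For $x\in X_1$ we have $\|\gamma^{1/2}g_x\|^2=\cI(x)\ge1/20$. If $\delta_1$ is small, \eqref{HS} and \eqref{cmp} show that $\eta\|\mathsf R\delta_x\|^2\ge c$ on at least half of $\T$. Stationarity and \eqref{tor} give the first claim.

For the second claim let $u(x)=\cos(qx_1)$, with an admissible frequency $q$ comparable to $\eta^{1/2}$. Divide $\T$ into cubes whose side is one period. In most of them $X_1$ has density at least $9/10$. Poincar\'e's inequality in these cubes gives $\cR(u)\ge c\eta N^3$. By (G4),
\[
\|[\hat T,u]\|_{HS}^2=2\cE(u)\ge c\eta N^3 .
\]
For small $\delta_1$, \eqref{HS} and \eqref{cmp} yield $\eta\|[\mathsf R,u]\|_{HS}^2\ge cN^3$. Since $(u(x)-u(y))^2\le C\min(1,\eta|x-y|^2)$, the second claim follows from stationarity, \eqref{tor} and \eqref{dos}.

{\it Conclusion.} Return to the original variables. By the first bound in \eqref{two}, for almost every $E\in I$ the boundary value is positive with positive probability. By Fubini's theorem, every subinterval of $I$ meets $\sigma_{ac}(H)$ with positive probability. The closed set $\sigma_{ac}(H)$ is almost surely nonrandom \cite{KM}. This proves (i).

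For (ii), put $z=E+i/T$ and $h=\min(|x|,\sqrt T)$. Plancherel's theorem gives
\[
\frac{M_f(T)}T\ge\frac1{\pi T^2}\int_I\rd E\int_\Lambda\rd x'\;\bE\,\|h\,(H-z)^{-1}f(H)\delta_{x'}\|^2 .
\]
Replacing $f(H)$ by $f(E)$ changes the vector by at most $C\sqrt T\,\|(H-i)^{-1}\delta_{x'}\|$. By \eqref{two} and \eqref{dos}, the expectation is therefore at least $c(E)|f(E)|^2T^2-O(T)$, for almost every $E\in I$. Fatou's lemma completes the proof. $\;\;\Box$

\appendix
\section{Estimates on propagators}\label{app}

\subsection{Proof of Lemma \ref{cut}}

Put $\rho_j=s_j^{-1/100}$. Cover the $2\rho_j$-neighbourhood of each group of stage $j$ by at most $p$ balls of radius at most $C\rho_j$, whose doubles are disjoint. This is achieved by repeatedly merging two balls whose doubles meet.

Let $\Phi_j$ send each of these balls to its centre, be the identity outside the doubles, and interpolate radially. It is $2$-Lipschitz and moves points by at most $C\rho_j$.

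The map $\Phi_{j-1}\circ\dots\circ\Phi_1$ moves points by less than $\rho_j$. So $\Phi=\Phi_k\circ\dots\circ\Phi_1$ is locally constant within distance $10$ of every hole. Its Lipschitz constant is at most $2^k\le\log(1/s)$. Let $\tilde f$ be $f\circ\Phi$, mollified on the unit scale. $\;\;\Box$

\subsection{Proof of Lemma \ref{norms}}

By \eqref{ward}, $\|T\|_{2\to2}\le C$ and $\int\gamma|g_y|^2=\im\tG(y,y)$. Hence $|Tf|\le C\|f\|_2$ on $X^+$. Interpolation gives the bound on $\|T\|_{2\to q}$.

On $X^+$, the functions $\cH Tf$ and $\cH\tg_y$ are locally bounded in $L^2(\rd x)$, by $C\|f\|_2$ and by $C$ respectively. The H\"older bounds follow from interior $H^2$ estimates and the embedding $H^2\subset C^{1/2}$.

By Young's inequality, the part of $T$ with kernel $\Gamma$ has norm $O(s^{1/2})$ from $L^2$ to $L^2$ and from $L^{4/3}$ to $L^4$. The part with kernel $\tG$ has norm at most $C\e$ from $L^1$ to $L^4$ and from $L^{4/3}$ to $L^\infty$. It therefore has norm at most $C\e$ from $L^{8/7}$ to $L^8$. Since
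\[
(\tfrac34,\tfrac14)=\tfrac23(\tfrac78,\tfrac18)+\tfrac13(\tfrac12,\tfrac12),
\]
the Riesz--Thorin theorem gives $\|T\|_{4/3\to4}\le C\e^{2/3}$. Finally,
\[
\|g_yTf\|_2\le\|\tg_y\|_4\|Tf\|_4+Cs^{1/2}\|Tf\|_\infty\le C\e\|f\|_2 .\qquad\Box
\]

\subsection{Proof of Lemma \ref{loc}}

(a) This is a Combes--Thomas argument \cite{CT} with a weight that is constant on the holes. Apply Lemma \ref{cut} to $f=|\cdot-y|$, and put
\[
\Phi=\exp\big(s^{9/8}(\tilde f-\ell/100)_+\big).
\]
Take the imaginary part of $\langle\Phi^2g_y,\cH g_y\rangle$. Since $\Phi=1$ near $y$,
\[
\int\gamma\Phi^2|g_y|^2\le\im\tG(y,y)+2\int\Phi|\nabla\Phi|\,|g_y|\,|\nabla g_y| .
\]
The last integrand is supported in $X_8$, away from $y$. By Caccioppoli's inequality, the last term is at most $Cs^{1/8}\log(1/s)$ times the left side. Hence $\|\Phi g_y\|_2\le C$.

Let $\chi$ be a cutoff from Lemma \ref{cut}, equal to $1$ near $x$ and to $0$ near $y$. Choose it with gradient at distance about $|x-y|/2$ from $y$. Then $G(x,y)=\int g_x[\cH,\chi]g_y$, and (a) follows.

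(b) Let $\chi$ be such a cutoff to the ball with centre $y$ and radius $\ell/2$, adapted to the holes of both operators. Then
\[
g'_y=\chi g_y-G'[\cH,\chi]g_y .
\]
The source in the last term is negligible and is supported in $X_8$. Apply \eqref{ward} to $G'$ for the first claim. For the second, pair the source with $g_x'$.

(c) By (a), the difference of the squared kernels is bounded by a negligible multiple of
$(1+|x-y|^{-1})\exp(-s^{5/4}|x-y|/2)$. The claims for $\|\tg_y\|_4$, $A$ and $P$ follow by integration. For $\cE$, write $u=(u-v)+v$ and use $\int|v(x+z)-v(x)|^2\rd x\le|z|^2\int|\nabla v|^2$. $\;\;\Box$

\subsection{Proof of Lemma \ref{match}}

(a) We have $g'_y-g_y=G'(w\phi g_y)$, and $\|T'\|_{2\to2}\le C$ by \eqref{ward}. Thus $\|g'_y-g_y\|_2\le C\|\phi g_y\|_2$. In particular $\|g_y'\|_2\le C$, so $T'$ is bounded from $L^2$ to $L^\infty$ and to $L^4$. This proves the first two claims, and the Schur test proves the claim for $A$.

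For $\cE$, use $2\cE(u)=\|\gamma^{1/2}[G,u]\gamma^{1/2}\|_{HS}^2$ together with
\[
[G',u]=(1+G'w\phi)[G,u](1+w\phi G').
\]
The claim for $\cR$ is immediate.

(b) We must solve
\[
\phi=(\tG(x,x)-\theta)+A_w\phi+\mathcal Q(\phi),\qquad A_w\phi=A\big(\phi w/(s\omega)\big).
\]
The remainder $\mathcal Q$ is the second order term of the resolvent expansion. On the ball of radius $t$ in $L^\infty(X)$ it is bounded by $Ct^2$ and is $Ct$-Lipschitz. By the contraction principle, it suffices to bound $(1-A_w)^{-1}$ on $L^\infty$.

The operator $A_w$ is bounded on $L^\infty$. The terms of its kernel that contain $\Gamma$ contribute only $O(s)$ to this norm. The remaining kernel $\tG^2$ has rows that are bounded in $L^2(s\omega)$. By Lemma \ref{loc}(a), $A_w^n\phi(x)$ depends on $\phi$ outside the ball of radius $n\ell$ only negligibly. Hence, for fixed $n$,
\[
\|A_w^n\|_{\infty\to\infty}\le C_n\big(s+\ell^{3/2}\zeta^{n-1}\big).
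\]
This is less than $1/2$ for a suitable $n$ depending only on $b$. $\;\;\Box$

\subsection{Proof of Lemma \ref{init}}

Here $w=s=s_0$ and $a$ is constant. On $\R^3$, a constant $\theta$ gives
\[
G(x,0)=\frac{e^{ik|x|}}{4\pi|x|},\qquad k^2=1+a+s\theta .
\]
The matching condition is $\theta=ik/4\pi$. It has a solution with $k=1+O(s^{0.99})$ and $\im k=s/8\pi$. Then $|\tG|\le2/3$ and $\|\tg_y\|_4^4\le Cs$.

The operator $A$ is the Fourier multiplier
\[
\frac{s}{4\pi|q|}\int_0^\infty e^{2ikt}\,\frac{\sin|q|t}{t}\,\rd t=O(s\log(1/s)).
\]
The form $\cE$ has the multiplier $s\cI^2(1-t^{-1}\arctan t)$, where $t=4\pi|q|/s$. For $t\ge4/\zeta$ this is at least $(1-\zeta/2)s\cI^2$. For smaller $t$ it is at least $3|q|^2$. The multiplier of $\cR$ is at most $\min(\alpha s\cI^2,\kappa|q|^2)$. So $\cE\ge\cR$ with $\alpha=1-\zeta/2$ and $\kappa=3$.

Periodization changes $G$ negligibly. Lemmas \ref{loc}(c) and \ref{match} finish the proof. $\;\;\Box$

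\end{document}
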